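\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Pc{\mathcal{P}}
\def\eb{\mathbf{e}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\begin{document}

\title[Castelnuovo's inequality and additive volume]{Castelnuovo's inequality and the volume of a set with small sumset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freiman's $3k-4$ theorem bounds the length of a set of $k$ integers in terms of the size of its sumset. Freiman, Serra and Spiegel conjectured an extension to sets of any dimension, and also a sharp bound for the volume of a one-dimensional set consisting of $s$ segments. The first was known in full only in dimension one, and the second only for $s\le 4$. In this paper, by applying Castelnuovo theory to the toric variety of the set, we prove the $3k-4$ theorem in every dimension and the segment conjecture for every $s$. As an application, we show that the sets in the range of the $3k-4$ theorem span Castelnuovo polytopes, and we remove the exponential size assumption from Stanchescu's theorem on parallel lines.
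\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a set of $k$ elements in a torsion-free abelian group, and put $2A=A+A$. A map $\varphi$ from $A$ to an abelian group is a \textit{Freiman homomorphism} if $a+b=a'+b'$ implies $\varphi(a)+\varphi(b)=\varphi(a')+\varphi(b')$. Two sets are \textit{isomorphic} if there is a bijection between them which is a Freiman homomorphism in both directions. The \textit{dimension} of $A$ is the largest $d$ such that $A$ is isomorphic to a set $B\subset\ZZ^d$ lying in no hyperplane. The \textit{volume} $\vol(A)$ is the least value of $|\conv(B)\cap\ZZ^d|$ over all such $B$. For a one-dimensional set of integers, it is the number of terms of the shortest arithmetic progression containing the set.

For $A$ of dimension $d$ we call
\begin{equation}\label{eq:excess}
e(A)=|2A|-(d+1)k+\binom{d+1}{2}
\end{equation}
the \textit{excess} of $A$. Freiman's lemma \cite{Freiman} says that $e(A)\ge0$. In dimension one, a small excess forces a small volume.

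\begin{Theorem}[{Freiman's $3k-4$ theorem, \cite{Freiman}}]\label{thm:3k-4}
If $A$ has dimension one and $e(A)\le k-3$, that is, $|2A|\le 3k-4$, then $\vol(A)\le k+e(A)$.
\end{Theorem}

Freiman \cite{FreimanVolume} proposed an exact formula for the largest volume of a one-dimensional set with given $k$ and $|2A|$. It was extended to all dimensions by Freiman, Serra and Spiegel.

\begin{Conjecture}[{\cite[Conjecture 1]{FSS}}]\label{conj:volume}
Let $1\le c\le k-d-1$ and $0\le b\le k-d-c-1$. Among the $d$-dimensional sets $A$ with $k$ elements and
\begin{equation}\label{eq:param}
|2A|=(d+c)k-\binom{d+c+1}{2}+d+b+1,
\end{equation}
the maximum of $\vol(A)$ is $2^{c-1}(k-c+b)+1$.
\end{Conjecture}

For $c=1$ we have $b=e(A)$, and the conjecture predicts that Theorem \ref{thm:3k-4} holds in every dimension as long as $e(A)\le k-d-2$. Freiman \cite{Freiman} proved this in the plane for roughly the first third of that range. Stanchescu obtained the following result in higher dimensions.

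\begin{Theorem}[{\cite{Stanchescu}}]\label{thm:stanchescu}
Let $d\ge2$, and let $A\subset\ZZ^d$ be a set of $k$ points lying in no hyperplane. Define $e(A)$ by \eqref{eq:excess}.
\begin{enumerate}[{\rm(1)}]
\item If $k>3\cdot4^d$ and $e(A)<(k-d-4)/3$, then $A$ lies on $d$ parallel lines.
\item If $A$ lies on $d$ parallel lines and $e(A)\le k-d-2$, then $A$ is covered by $d$ arithmetic progressions with a common difference and at most $k+e(A)$ terms in total.
\end{enumerate}
\end{Theorem}

These results do not reach the remaining two thirds of the range, where $A$ need not lie on $d$ parallel lines. For $c\ge2$, Conjecture \ref{conj:volume} is known for one-dimensional sets with $|2A|=3k-3$, for large one-dimensional sets with $|2A|\le(3+\varepsilon)k$, for the so-called chains \cite{FS}, and for unions of three segments \cite{FSS}. Here a \textit{segment} is a set of consecutive integers. See \cite{FSS} for an account of these cases. That paper also poses a second problem and solves it for $s\le4$.

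\begin{Conjecture}[{\cite[Conjecture 2]{FSS}}]\label{conj:segments}
Let $A\subset\ZZ$ be a one-dimensional set of $k$ elements which is a union of $s\le k-1$ disjoint segments. Then $\vol(A)\le2^{s-1}(k-s)+1$.
\end{Conjecture}

Our approach comes from the work of Tsuchiya \cite{Tsuchiya}, who extended a theorem of Kawaguchi \cite{Kawaguchi} to a characterization of the lattice polytopes whose toric varieties attain Castelnuovo's bound. The idea there is that, for a spanning polytope, every term of a Castelnuovo-type inequality is a lattice point count. Hofscheier, Katth\"an and Nill \cite{HKN} use the uniform position principle in the same way. We apply this idea to the linear system given by $A$, which need not be complete. Then $|2A|$ is a value of the Hilbert function and the degree controls $\vol(A)$. Moreover, the dimension of $A$ is the dimension of a component of an intersection of quadrics. The main theorem of this paper is the following.

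\begin{Theorem}\label{main}
Let $A$ be a set of dimension $d\ge1$ with $k\ge d+2$ elements.
\begin{enumerate}[{\rm(1)}]
\item If $e(A)\le k-d-2$, then $\vol(A)\le k+e(A)$.
\item If $e(A)=k-d-1$, then $\vol(A)\le 2k-d$.
\end{enumerate}
The bound in {\rm(1)} is attained for every value of the excess in its range, and the bound in {\rm(2)} is attained whenever $k\ge d+4$.
\end{Theorem}

Part (1) is the case $c=1$ of Conjecture \ref{conj:volume} for all $k$, $d$ and $b$. Part (2) determines the maximum for $(c,b)=(2,1)$, where the conjectured value is $2k-1$. Thus the formula in Conjecture \ref{conj:volume} has to be modified when $d\ge2$. Example \ref{ex:sharp} suggests the value
\begin{equation}\label{eq:corrected}
2^{c-1}(k-d-c+b+1)+d,
\end{equation}
which agrees with the original one when $c=1$ or $d=1$. We do not prove that \eqref{eq:corrected} is an upper bound in general. Corollary \ref{cor:lift} proves it, for every $c$, for a class of sets which contains the examples attaining it.

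The same method settles Conjecture \ref{conj:segments}, and it does so in every dimension.

\begin{Theorem}\label{thm:segments}
Let $A$ be a set of dimension $d$ with $k$ elements. Suppose that $A$ is a union of $s\le k-1$ disjoint arithmetic progressions with a common difference. Then
\[
\vol(A)\le 2^{s-d}(k-s)+d.
\]
This bound is attained whenever $1\le d\le s\le k-2$.
\end{Theorem}

The algebraic geometry that we use is classical. So is the interpretation of sumsets as Hilbert functions, which goes back to Khovanskii \cite{Khovanskii}; see also \cite{CEM,EM}. The new point is to apply Castelnuovo theory and B\'ezout's theorem to the volume problem.

We set up the correspondence in Section 2, and prove Theorems \ref{main} and \ref{thm:segments} in Sections 3 and 4. In Section 5 we combine Theorem \ref{main} with \cite{Tsuchiya} to describe the convex hull of $A$. We then show that Theorem \ref{thm:stanchescu} (1) holds for all $k$, with one exception in each dimension (Theorem \ref{thm:lines}).

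\section{Degree and quadrics}

This section expresses the additive invariants of $A$ through a projective toric variety. We write $\eb_1,\dots,\eb_d$ for the standard basis of $\ZZ^d$.

A finite set $A\subset\ZZ^d$ is \textit{spanning} if it generates $\ZZ^d$ as an affine lattice. A spanning set is \textit{reduced} if every Freiman homomorphism $A\to\CC$ is the restriction of an affine function. A reduced subset of $\ZZ^d$ has dimension $d$. The next lemma is standard (cf. \cite{KL}).

\begin{Lemma}\label{lem:model}
Every finite set $A$ of dimension $d$ is isomorphic to a reduced set $A'\subset\ZZ^d$, and $\vol(A)=|\conv(A')\cap\ZZ^d|$.
\end{Lemma}

\begin{proof}
Take the free abelian group on symbols $[a]$, $a\in A$. Divide it by the relations $[a]+[b]=[a']+[b']$ for which $a+b=a'+b'$, and then by its torsion subgroup. Call the quotient $M$. Sending every $[a]$ to $1$ defines a homomorphism $M\to\ZZ$. Its fiber over $1$ is an affine lattice $L$, generated by $A'=\{[a]:a\in A\}$.

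Every Freiman homomorphism from $A$ to a torsion-free group extends to an affine map on $L$. Hence $A'$ is reduced. Applying this extension property to the inclusion of $A$ in its ambient group shows that $a\mapsto[a]$ is an isomorphism. It also shows that every isomorphic copy $B$ of $A$ is an affine image of $A'$, so $L$ has rank $d$. If $B\subset\ZZ^d$ lies in no hyperplane, then the affine map $L\to\ZZ^d$ is injective. It therefore embeds $\conv(A')\cap L$ in $\conv(B)\cap\ZZ^d$.
\end{proof}

Let $A\subset\ZZ^d$ be a spanning set of $k$ points and put $\Pc=\conv(A)$. We define $e(A)$ by \eqref{eq:excess} even if $A$ is not reduced. Let $\Vol(\Pc)$ be the normalized volume of $\Pc$, that is, $d!$ times its Euclidean volume. The \textit{$h^*$-vector} of $\Pc$ is defined by
\[
1+\sum_{m\ge1}|m\Pc\cap\ZZ^d|\,t^m=\frac{h_0^*+h_1^*t+\dots+h_d^*t^d}{(1-t)^{d+1}}.
\]
Its entries are nonnegative integers with sum $\Vol(\Pc)$. Moreover, $h_0^*=1$ and $h_1^*=|\Pc\cap\ZZ^d|-d-1$ (see \cite{BeckRobins}). The sum $\Delta(\Pc)=h_2^*+\dots+h_d^*$ is the $\Delta$-genus considered in \cite{Tsuchiya}. It satisfies
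\begin{equation}\label{eq:delta}
|\Pc\cap\ZZ^d|+\Delta(\Pc)=\Vol(\Pc)+d,\qquad \Delta(\Pc)\ge0.
\end{equation}

Let $X_A\subset\PP^{k-1}$ be the closure of the image of the map
\[
(\CC^*)^d\to\PP^{k-1},\qquad t\mapsto[\,t^a\,]_{a\in A}.
\]
It is an irreducible variety of dimension $d$, and it is nondegenerate, that is, contained in no hyperplane. Let $H_Y$ denote the Hilbert function of a projective variety $Y$. Since $A$ is spanning, we have (cf. \cite[Chapter 4]{Sturmfels})
\begin{itemize}
\item $\deg X_A=\Vol(\Pc)$,
\item $H_{X_A}(2)=|2A|$.
\end{itemize}
Let $Z_A$ be the common zero set in $\PP^{k-1}$ of all quadrics containing $X_A$.

\begin{Lemma}\label{lem:component}
If $A\subset\ZZ^d$ is reduced, then $X_A$ is an irreducible component of $Z_A$.
\end{Lemma}

\begin{proof}
Let $T\subset\PP^{k-1}$ be the torus on which no coordinate vanishes. The binomials $z_az_b-z_{a'}z_{b'}$ with $a+b=a'+b'$ vanish on $X_A$, and they define a closed subgroup $G\subset T$. The Lie algebra of $G$ is the space of Freiman homomorphisms $A\to\CC$ modulo constants. Since $A$ is reduced, $\dim G=d$.

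Let $Y$ be an irreducible closed set with $X_A\subset Y\subset Z_A$. Then $Y\cap T$ is dense in $Y$ and is contained in $G$. Hence $\dim Y\le d$, and so $Y=X_A$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin by recalling two classical facts on general linear sections. A finite subset of $\PP^n$ is in \textit{linearly general position} if any $n+1$ or fewer of its points are linearly independent.

\begin{Lemma}[{\cite[Chapter III, \S\S1--2]{ACGH}}]\label{lem:classical}
Let $n,d\ge1$.
\begin{enumerate}[{\rm(1)}]
\item Let $X\subset\PP^{n+d}$ be an irreducible nondegenerate complex variety of dimension $d$. A general linear subspace $\Lambda\cong\PP^n$ meets $X$ in $\deg X$ distinct points, which span $\Lambda$ and are in linearly general position.
\item {\rm(Castelnuovo's lemma)} Let $\Gamma\subset\PP^n$ consist of at least $2n+3$ points in linearly general position. If $H_\Gamma(2)\le2n+1$, then $\Gamma$ lies on a rational normal curve of degree $n$.
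\end{enumerate}
\end{Lemma}

Part (1) is the general position theorem, applied to a general curve section of $X$. That section is irreducible and nondegenerate by Bertini's theorem. In part (2), the case $n=1$ is trivial.

The next statement is Castelnuovo's inequality written in terms of $A$. We include the argument, which is the usual one (cf. \cite{Harris}).

\begin{Proposition}\label{prop:castelnuovo}
Let $A\subset\ZZ^d$ be a spanning set of $k\ge d+2$ points. Put $\Pc=\conv(A)$ and $n=k-d-1$. Then
\[
e(A)\ge\min\{\Vol(\Pc)-n-1,\ n\}\ge0.
\]
In particular, if $e(A)\le n-1$, then $\Vol(\Pc)\le n+1+e(A)$.
\end{Proposition}

\begin{proof}
The variety $X_A$ has codimension $n$. Let $\Lambda\cong\PP^n$ be a general linear subspace and put $\Gamma=X_A\cap\Lambda$. By Lemma \ref{lem:classical} (1), $|\Gamma|=\Vol(\Pc)\ge n+1$.

Let $Y\subset\PP^r$ be irreducible, nondegenerate and of positive dimension, and let $Y'$ be its section by a general hyperplane $\{x=0\}$. Restriction to $Y'$ kills the products of $x$ with linear forms. These span a space of dimension $r+1$ in the homogeneous coordinate ring of $Y$, because that ring is a domain. Hence $H_Y(2)\ge r+1+H_{Y'}(2)$. Applying this $d$ times gives
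\[
|2A|\ge k+(k-1)+\dots+(k-d+1)+H_\Gamma(2)=dk-\binom d2+H_\Gamma(2).
\]
Since $(d+1)k-\binom{d+1}2=dk-\binom d2+n+1$, this reads
\begin{equation}\label{eq:section}
H_\Gamma(2)\le n+1+e(A).
\end{equation}

Now choose $\Gamma'\subset\Gamma$ with $|\Gamma'|=\min\{|\Gamma|,2n+1\}$, and let $p\in\Gamma'$. Split $\Gamma'\setminus\{p\}$ into two sets of at most $n$ points. By linearly general position, each of them lies in a hyperplane of $\Lambda$ which misses $p$. The union of the two hyperplanes is a quadric which contains $\Gamma'\setminus\{p\}$ and not $p$. Thus $\Gamma'$ imposes independent conditions on quadrics, and
\[
H_\Gamma(2)\ge\min\{\Vol(\Pc),2n+1\}.
\]
Together with \eqref{eq:section}, this proves the claim.
\end{proof}

When $e(A)=n$, the proposition gives no bound on the volume, and we have to use that $A$ is reduced.

\begin{Proposition}\label{prop:next}
In the notation of Proposition \ref{prop:castelnuovo}, suppose that $A$ is reduced and $e(A)=n$. Then $\Vol(\Pc)\le2n+2$.
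\end{Proposition}

\begin{proof}
By Lemma \ref{lem:component}, $X_A$ is a component of $Z_A$. It meets the other components in a set of dimension at most $d-1$. The general subspace $\Lambda$ has codimension $d$, so it misses this set. Hence no point of $\Gamma=X_A\cap\Lambda$ lies on another component of $Z_A$.

Suppose that $|\Gamma|=\Vol(\Pc)\ge2n+3$. By \eqref{eq:section}, $H_\Gamma(2)\le2n+1$. Lemma \ref{lem:classical} (2) gives a rational normal curve $C\subset\Lambda$ through $\Gamma$. A quadric containing $X_A$ meets $C$ in more than $2n=2\deg C$ points, and so it contains $C$. Thus $C\subset Z_A$. As $C$ is irreducible and contains $\Gamma$, it follows that $C\subset X_A$. This contradicts the finiteness of $X_A\cap\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:model} we may assume that $A\subset\ZZ^d$ is reduced. Then $\vol(A)\le\Vol(\Pc)+d$ by \eqref{eq:delta}. In case (1), Proposition \ref{prop:castelnuovo} gives
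\[
\vol(A)\le n+1+e(A)+d=k+e(A).
\]
In case (2), Proposition \ref{prop:next} gives $\vol(A)\le2n+2+d=2k-d$. The bounds are attained by Example \ref{ex:sharp} below, with $c=1$ and with $(c,b)=(2,1)$ respectively.
\end{proof}

The following sets are pyramids over the known one-dimensional examples (cf. \cite{FS}).

\begin{Example}\label{ex:sharp}
Let $c$ and $b$ be as in Conjecture \ref{conj:volume}. Put $q=k-d-c+2$ and $\ell=q-1+b$. Then $q\ge3$ and $\ell\le2q-4$. The set $B=\{0,1,\dots,q-2\}\cup\{\ell\}$ has $q$ elements, and
\[
2B=\{0,1,\dots,\ell+q-2\}\cup\{2\ell\}
\]
has $2q-1+b$ elements. Define a set of $k$ points by
\[
A=\bigl\{x\eb_1: x\in B\cup\{2\ell,4\ell,\dots,2^{c-1}\ell\}\bigr\}\cup\{\eb_2,\dots,\eb_d\}\subset\ZZ^d.
\]
We have $\ell+0=u+v$ for some $u,v\in\{0,\dots,q-2\}$, and $2^i\ell+0=2^{i-1}\ell+2^{i-1}\ell$. So a Freiman homomorphism on $A$ is determined by its values at $0,\eb_1,\dots,\eb_d$. Hence $A$ is reduced.

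Add the points outside $B\eb_1$ one at a time, in the order listed. When the current set has $j$ elements, a point $2^i\ell\eb_1$ creates $j$ new sums and a point $\eb_i$ creates $j+1$. Therefore
\[
|2A|=2q-1+b+\sum_{j=q}^{k-1}(j+1)-(c-1),
\]
which equals the right-hand side of \eqref{eq:param}. Finally, $\vol(A)=2^{c-1}\ell+d$, which is the number \eqref{eq:corrected}.
\end{Example}

\begin{Remark}
Eisenbud and Harris conjectured extensions of Castelnuovo's lemma to larger values of $H_\Gamma(2)$; see \cite{EGH}. Such extensions are what the proof of Proposition \ref{prop:next} would require for $c=2$ and larger $b$. The paper \cite{EGH} also conjectures a bound of the same shape as \eqref{eq:corrected} for points in uniform position which are cut out by quadrics.
\end{Remark}

\section{Proof of Theorem \ref{thm:segments}}

In this section we compare $A$ with sets of larger dimension. Let $A\subset\ZZ^d$ be spanning. A spanning set $\widetilde A\subset\ZZ^D$ is a \textit{lift} of $A$ if some affine map $\ZZ^D\to\ZZ^d$ restricts to a bijection $\widetilde A\to A$. This bijection need not be an isomorphism.

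\begin{Proposition}\label{prop:bezout}
Let $A\subset\ZZ^d$ be reduced, and let $\widetilde A\subset\ZZ^D$ be a lift of $A$. Then
\[
\vol(A)\le 2^{D-d}\Vol(\conv(\widetilde A))+d.
\]
\end{Proposition}

\begin{proof}
We use the bijection to regard $X_A$ and $X_{\widetilde A}$ as subvarieties of the same $\PP^{k-1}$. Write the affine map as $x\mapsto Lx+w$. For $t\in(\CC^*)^d$, the character $x\mapsto t^{Lx}$ of $\ZZ^D$ is a point of $(\CC^*)^D$. Its image in $X_{\widetilde A}$ is $[\,t^a\,]_{a\in A}$. Hence $X_A\subset X_{\widetilde A}$.

Let $Y$ be any irreducible variety which properly contains $X_A$. By Lemma \ref{lem:component}, $Y\not\subset Z_A$. So some quadric $Q$ contains $X_A$ and not $Y$. Choose a component $Y'$ of $Y\cap Q$ containing $X_A$. Then $\dim Y'=\dim Y-1$, and $\deg Y'\le2\deg Y$ by B\'ezout's theorem \cite[Theorem I.7.7]{Hartshorne}.

Starting from $X_{\widetilde A}$, we reach $X_A$ after $D-d$ such steps. Therefore
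\[
\Vol(\conv(A))=\deg X_A\le2^{D-d}\deg X_{\widetilde A}=2^{D-d}\Vol(\conv(\widetilde A)).
\]
The claim now follows from Lemma \ref{lem:model} and \eqref{eq:delta}.
\end{proof}

Put $\mathbf u_1=0$ and $\mathbf u_i=\eb_{i-1}\in\ZZ^{s-1}$ for $2\le i\le s$. Let $\ell_1,\dots,\ell_s$ be nonnegative integers, not all zero. The \textit{Lawrence prism} with heights $\ell_1,\dots,\ell_s$ is the convex hull of
\begin{equation}\label{eq:prism}
\{(\mathbf u_i,j):1\le i\le s,\ 0\le j\le\ell_i\}\subset\ZZ^{s-1}\times\ZZ.
\end{equation}
The set \eqref{eq:prism} is spanning and consists of all the lattice points of the prism. Integrating the height over the base simplex shows that the normalized volume is $\ell_1+\dots+\ell_s$.

\begin{proof}[Proof of Theorem \ref{thm:segments}]
Let $v$ be the common difference. If $a,a+v,a',a'+v\in A$ and $\varphi$ is a Freiman homomorphism, then
\[
\varphi(a+v)-\varphi(a)=\varphi(a'+v)-\varphi(a').
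\]
So the hypothesis is preserved by isomorphisms. By Lemma \ref{lem:model} we may assume that $A\subset\ZZ^d$ is reduced.

Write the progressions as $\{x_i+jv:0\le j\le\ell_i\}$ for $1\le i\le s$. Then $\ell_1+\dots+\ell_s=k-s\ge1$. The affine map $(\mathbf u_i,j)\mapsto x_i+jv$ shows that \eqref{eq:prism} is a lift of $A$ with $D=s$. Its convex hull has normalized volume $k-s$. Proposition \ref{prop:bezout} now gives $\vol(A)\le2^{s-d}(k-s)+d$.

For $d\le s\le k-2$, take $b=0$ and $c=s-d+1$ in Example \ref{ex:sharp}. That set consists of a progression with $k-s+1$ terms and $s-1$ further points. Its volume is $2^{s-d}(k-s)+d$.
\end{proof}

The case $d=1$ is Conjecture \ref{conj:segments}. Other lifts can be handled by Proposition \ref{prop:castelnuovo}.

\begin{Corollary}\label{cor:lift}
Let $A\subset\ZZ^d$ be reduced and satisfy \eqref{eq:param}, with $c$ and $b$ as in Conjecture \ref{conj:volume}. Suppose that $A$ has a lift $\widetilde A\subset\ZZ^{d+c-1}$ with $|2\widetilde A|=|2A|+c-1$. Then $\vol(A)$ is at most \eqref{eq:corrected}.
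\end{Corollary}

\begin{proof}
Put $D=d+c-1$. By \eqref{eq:param}, $|2\widetilde A|=(D+1)k-\binom{D+1}{2}+b$. Thus $e(\widetilde A)=b\le k-D-2$. Proposition \ref{prop:castelnuovo} gives $\Vol(\conv(\widetilde A))\le k-D+b$, and we conclude by Proposition \ref{prop:bezout}.
\end{proof}

The sets in Example \ref{ex:sharp} have such a lift, obtained by replacing the $c-1$ points $2^i\ell\eb_1$ with new basis vectors. Hence Corollary \ref{cor:lift} is sharp for all $k$, $d$, $c$ and $b$.

\section{An application of the main theorem}

We now describe the sets to which Theorem \ref{main} (1) applies. For a lattice polytope $\Pc$, let $\deg(\Pc)$ be the largest $i$ with $h_i^*\ne0$. We call $\Pc$ \textit{spanning} if $\Pc\cap\ZZ^d$ is spanning, and \textit{Castelnuovo} if its polarized toric variety is a Castelnuovo variety in the sense of \cite{Tsuchiya}. Two lattice polytopes, or two sets of lattice points, are \textit{equivalent} if an affine isomorphism of their lattices carries one to the other. For $d\ge2$ and $m\ge1$, put
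\[
\mathcal T_{d,m}=\conv(0,m\eb_1,m\eb_2,\eb_3,\dots,\eb_d).
\]
We need the following known results.

\begin{Lemma}\label{lem:known}
Let $\Pc\subset\RR^d$ be a $d$-dimensional lattice polytope.
\begin{enumerate}[{\rm(1)}]
\item {\rm\cite[Corollary 1.6]{HKN}} If $\Pc$ is spanning, then $h_1^*\le h_j^*$ for $2\le j<\deg(\Pc)$.
\item {\rm\cite[Theorem 1.5]{Tsuchiya}} If $\Pc$ is spanning, $h_1^*=h_j^*$ for $2\le j<\deg(\Pc)$, and $h_1^*\ge h^*_{\deg(\Pc)}$, then $\Pc$ is Castelnuovo.
\item {\rm\cite{Treutlein}} If $\deg(\Pc)=2$, then either $h_1^*\le3h_2^*+3$, or $\Pc$ is equivalent to $\mathcal T_{d,3}$, for which $(h_1^*,h_2^*)=(7,1)$.
\item {\rm\cite{BN}} If $\deg(\Pc)\le1$, then $\Pc$ is equivalent either to a Lawrence prism or to $\mathcal T_{d,2}$, for which $h_1^*=3$.
\end{enumerate}
\end{Lemma}

\begin{Theorem}\label{thm:hull}
Let $A\subset\ZZ^d$ be a spanning set of $k\ge d+2$ points with $e(A)\le k-d-2$. Put $\Pc=\conv(A)$, and let $u$ be the number of lattice points of $\Pc$ not in $A$. Then $\Pc$ is a Castelnuovo polytope with $\deg(\Pc)\le2$, and
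\[
u+h_2^*\le e(A).
\]
\end{Theorem}

\begin{proof}
Put $n=k-d-1$, so that $h_1^*=n+u\ge1$. The polytope $\Pc$ is spanning because $A$ is. By Proposition \ref{prop:castelnuovo} and \eqref{eq:delta},
\[
u+\Delta(\Pc)=\Vol(\Pc)-n-1\le e(A)\le n-1.
\]
In particular, $h_2^*\le\Delta(\Pc)<h_1^*$. Lemma \ref{lem:known} (1) then forces $\deg(\Pc)\le2$, and so $\Delta(\Pc)=h_2^*$. Lemma \ref{lem:known} (2) shows that $\Pc$ is Castelnuovo.
\end{proof}

As a consequence, the assumption $k>3\cdot4^d$ in Theorem \ref{thm:stanchescu} (1) can be replaced by $k\ne d+8$.

\begin{Theorem}\label{thm:lines}
Let $d\ge2$, and let $A\subset\ZZ^d$ be a set of $k\ge d+2$ points lying in no hyperplane. Suppose that
\[
|2A|<\Bigl(d+\frac43\Bigr)k-\frac{3d^2+5d+8}{6}.
\]
Then one of the following holds.
\begin{enumerate}[{\rm(1)}]
\item The set $A$ is covered by $d$ arithmetic progressions with a common difference and at most $k+e(A)$ terms in total.
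\item We have $k=d+8$, and $A$, taken in the affine lattice it generates, is equivalent to $\mathcal T_{d,3}\cap\ZZ^d$.
\end{enumerate}
\end{Theorem}

\begin{proof}
After replacing $\ZZ^d$ with the affine lattice generated by $A$, we may assume that $A$ is spanning. With $n=k-d-1$, the hypothesis reads $e(A)<(n-3)/3$. Since $e(A)\ge0$, we have $n\ge4$. Theorem \ref{thm:hull} applies, and we use its notation.

Suppose first that $\deg(\Pc)=2$. If $h_1^*\le3h_2^*+3$, then
\[
n\le h_1^*\le3h_2^*+3\le3e(A)+3,
\]
which contradicts the hypothesis. By Lemma \ref{lem:known} (3), $\Pc$ is therefore equivalent to $\mathcal T_{d,3}$. Then $n+u=7$ and
\[
u+1\le e(A)<\frac{4-u}{3}.
\]
This forces $u=0$, and (2) holds.

Suppose next that $\deg(\Pc)\le1$. Since $h_1^*\ge n\ge4$, Lemma \ref{lem:known} (4) shows that $\Pc$ is equivalent to a Lawrence prism. Its lattice points form $d$ progressions with a common difference, and there are $k+u\le k+e(A)$ of them. Thus (1) holds.
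\end{proof}

The last example shows that the inequality in Theorem \ref{thm:lines} must be strict. It also shows that Theorem \ref{main} (1) cannot be deduced from a covering by $d$ parallel lines.

\begin{Example}
Let $\ell\ge2$ and
\[
A=\{i\eb_1+j\eb_2:0\le i\le2,\ 0\le j\le\ell\}\cup\{\eb_3,\dots,\eb_d\}\subset\ZZ^d.
\]
Then $k=3\ell+d+1$. The planar part has $5(2\ell+1)$ sums and excess $\ell-1$, and adding the points $\eb_3,\dots,\eb_d$ does not change the excess. Hence $e(A)=\ell-1=(k-d-4)/3$.

Consider a family of parallel lines covering $A$. If the lines are parallel to the plane spanned by $\eb_1$ and $\eb_2$, then the planar part needs at least three of them and each of $\eb_3,\dots,\eb_d$ needs its own. Any other direction is the direction of at most one segment joining two points of $A$, and then at least $k-1$ lines are needed. In both cases there are more than $d$ lines.
\end{Example}

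\end{document}
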